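# Adaptive and Deterministic Fully Dynamic Spectral Sparsifiers for Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We maintain spectral sparsifiers of directed graphs under arc insertions and deletions, in the degree-balance preserving sense of Zhao (2025). The explicit algorithm of that paper has amortized update time $\tilde O(\varepsilon^{-2})$, needs an oblivious adversary, and adds $\tilde O(n)$ vertices. We maintain a sparsifier with $\tilde O(\varepsilon^{-2}n)$ arcs on the original vertex set, in *worst-case* update time $\tilde O(\varepsilon^{-1})$, against an *adaptive* adversary.

We then remove randomness altogether. For every $\varepsilon\ge n^{-o(1)}$ we give a *deterministic* algorithm with $n^{1+o(1)}$ arcs and worst-case update time $n^{o(1)}$. For every constant $\gamma>0$, the size can be made $n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$ with update time $n^{\gamma}\,\mathrm{poly}(\varepsilon^{-1})$.

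On undirected graphs both algorithms output a reweighted subgraph. In particular, $(1\pm\varepsilon)$-spectral sparsifiers can be computed deterministically in almost-linear time at every edge density.

## 1 Introduction

Fast solvers for directed Laplacian systems rest on the sparsifiers for Eulerian graphs of Cohen et al. [CKP+17]. A single arc update destroys the Eulerian property, so Zhao [Zha25] extended their notion of approximation to all directed graphs. Write $\vec L_G$ for the directed Laplacian of $G$, and $L_G$ for the Laplacian of its underlying undirected graph.

**Definition 1** (Degree-balance preserving approximation [Zha25]). A weighted directed graph $H$ on $V(G)$ is an *$\varepsilon$-approximation* of $G$ if for all $x,y\in\mathbb R^{V}$,
$$|x^\top(\vec L_G-\vec L_H)y|\le\varepsilon\sqrt{x^\top L_Gx\cdot y^\top L_Gy}.$$

Taking $y=\mathbf 1$ shows that each vertex has exactly the same out-degree minus in-degree in $H$ as in $G$.

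The main theorem of [Zha25] explicitly maintains a graph with $\tilde O(\varepsilon^{-2}n)$ arcs whose Schur complement onto $V$ is an $\varepsilon$-approximation. It has three limitations: auxiliary vertices, amortization, and an oblivious adversary. For undirected graphs, Probst Gutenberg, Yeh and Zöcklein [PYZ26] recently removed the last of these with a randomized, amortized algorithm.

We ask whether all three limitations can be removed at once, and whether randomness is needed at all.

### 1.1 Our results

Our first result removes all three limitations and also lowers the dependence of the update time on $\varepsilon$.

**Theorem 2** (Adaptive sparsifier). *For a fully dynamic directed graph with polynomially bounded integer weights, one can explicitly maintain an $\varepsilon$-approximation on the same vertex set with $\tilde O(\varepsilon^{-2}n)$ arcs. The worst-case update time and recourse are $\tilde O(\varepsilon^{-1})$. The guarantees hold with high probability against an adaptive adversary.*

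Our second result uses no randomness.

**Theorem 3** (Deterministic sparsifier). *In the same setting, an $\varepsilon$-approximation on the same vertex set can be maintained explicitly and deterministically with*

1. *$n^{1+o(1)}$ arcs and worst-case update time $n^{o(1)}$, for any $\varepsilon\ge n^{-o(1)}$; or*
2. *$n(\varepsilon^{-1}\log n)^{C_\gamma}$ arcs and worst-case update time $O(n^\gamma\varepsilon^{-C_\gamma})$, for any constant $\gamma>0$.*

For undirected graphs, both theorems give a reweighted subgraph that is a $(1\pm\varepsilon)$-spectral sparsifier. To our knowledge they are new in that case too.

| | Graphs | Error | Adversary | Update time |
|---|---|---|---|---|
| [ADK+16] | undirected | $\varepsilon$ | oblivious | $\mathrm{poly}(\varepsilon^{-1}\log n)$ amortized |
| [Zha25] | directed, extra vertices | $\varepsilon$ | oblivious | $\tilde O(\varepsilon^{-2})$ amortized |
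| [MPS25] | undirected | polylog factor | adaptive | $\tilde O(1)$ worst-case |
| [PYZ26] | undirected | $\varepsilon$ | adaptive | $\mathrm{poly}(\varepsilon^{-1}\log n)$ amortized |
| Theorem 2 | both | $\varepsilon$ | adaptive | $\tilde O(\varepsilon^{-1})$ worst-case |
| Theorem 3 | both | $\varepsilon$ | any (deterministic) | $n^{o(1)}$ worst-case |

Inserting the edges one at a time turns Theorem 3 into a static algorithm.

**Corollary 4.** *Let $G$ be an undirected graph with $m\ge n$ edges and polynomially bounded integer weights. For $\varepsilon\ge n^{-o(1)}$, a $(1\pm\varepsilon)$-spectral sparsifier with $n^{1+o(1)}$ edges can be computed deterministically in time $m^{1+o(1)}$. For constant $\gamma>0$, one with $n(\varepsilon^{-1}\log n)^{C_\gamma}$ edges can be computed deterministically in time $O(m^{1+\gamma}\varepsilon^{-C_\gamma})$.*

The fastest previous deterministic algorithm we know, due to Li and Vaughn [LV26], takes time $m^{1+o(1)}+\tilde O(n^2\varepsilon^{-9/2})$.

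The ideal statement would be a deterministic algorithm with the bounds of Theorem 2 whose output is always a subgraph. We fall short of it in two ways.

- The deterministic bounds lose subpolynomial factors. In particular, Corollary 4 does not reach the size $\tilde O(\varepsilon^{-2}n)$ of [LV26].
- On directed inputs the output contains $\tilde O(n)$ or $n^{1+o(1)}$ arcs that need not belong to $G$. Appendix B shows that avoiding them in Theorem 2 would give a nearly-linear time short cycle decomposition, which to our knowledge is open.

Unlike [Zha25], we assume integer weights, and we load an initial graph by insertions. For Theorem 2 this takes time $\tilde O(m/\varepsilon)$.

### 1.2 Overview

**Thinning.** On an expander it suffices to bound errors relative to degrees. After splitting vertices, the core task is as follows. Given a dynamic graph of maximum degree $d$, keep about a $1/K$ fraction of its edges, each with weight $K$, so that the adjacency matrix and all degrees change by at most $\delta d$.

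**Adaptivity.** Each vertex stores a sample of its own row of the adjacency matrix. We refresh these samples in batches, so that only $O(\log n)$ batches are in use at any time. The adversary merely selects rows from these batches, which costs a factor $O(\sqrt{\log n})$ in operator norm.

Each edge follows the sample of its more recently refreshed endpoint. This is a triangular truncation, and costs another logarithm. Degrees are controlled by repeatedly refreshing the vertex with the largest degree error. We show that this works for *any* process with small adjacency error (Lemma 13). Randomness is therefore confined to a static task.

**Patching.** The remaining imbalance is small, but it must be cancelled exactly. We round the imbalance vector separately at each binary scale and match positive to negative digits. A change then affects only a bounded number of arcs per scale.

**Derandomization.** The static task reduces to signing the edges so that the signed adjacency matrix $A$ has small norm. The trace method bounds this norm by a sum over all closed walks of some length, but there are too many of them to enumerate.

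We replace them by an almost-linear number of walks. Start from a small power of $A$, and apply Cauchy–Schwarz $r$ times. Each time, pair only walks whose endpoints agree in one more base-$b$ digit of their names. After $r$ steps every walk is closed. If the signs of the chosen walks nearly cancel, then $A$ has small norm outside a few vertices. Such signs can be found by conditional expectations.

### 1.3 Related works

**Dynamic sparsification.** Abraham et al. [ADK+16] began the study of dynamic spectral sparsifiers. Bernstein et al. [BBP+22] introduced the reduction to decremental expanders and proactive resampling of vertices. Our refresh schedule is a batched form of their resampling. We use the worst-case expander pruning of Meierhans, Probst Gutenberg and Saranurak [MPS25] as a black box.

The work closest to Theorem 2 is [PYZ26]. It also separates degree error from adjacency error, and repairs a degree by refreshing the offending vertex. Its analysis is amortized and rests on a matrix martingale, whereas ours is worst-case and deterministic outside the static sampler.

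**Directed graphs.** Sampling on expanders followed by patching is due to [CKP+17], and was made dynamic in [Zha25]. For the current static bounds see [PSZZ26].

**Deterministic sparsification.** Batson, Spielman and Srivastava [BSS12] obtain optimal size in polynomial time. Signings with small norm go back to Bilu and Linial [BL06]; see [JSS26] for recent polynomial-time algorithms. Our grouping of walks borrows from derandomized squaring [RV05], from the digit-by-digit collisions of Blum, Kalai and Wasserman [BKW03], and from short cycle decompositions [CGP+18, PY19].

## 2 Preliminaries

**Model.** The input is a simple directed graph on $n$ vertices. It starts empty, has integer weights in $[1,n^{O(1)}]$, and undergoes $n^{O(1)}$ updates. After each update the algorithm lists the changes to its output. Their number is the *recourse*, and it is at most the update time.

Logarithms are base $2$, and $\tilde O$ hides factors polylogarithmic in $n$. Fix an integer $\lambda=\Theta(\log n)$ such that every data structure below has fewer than $2^{\lambda-1}$ vertices and operations.

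All lists and dictionaries are balanced search trees with rank queries, made persistent by path copying. Thus an empty structure is created in constant time, and any past version (a *snapshot*) can be read with logarithmic overhead. A *dyadic interval* is a set of integers $(i2^j,(i+1)2^j]$. Its *parent* is the dyadic interval of twice the length containing it.

**Matrices.** For a directed graph with weights $w$,
$$\vec L_G=\sum_{(u,v)}w_{uv}(e_u-e_v)e_u^\top,\qquad L_G=\sum_{(u,v)}w_{uv}(e_u-e_v)(e_u-e_v)^\top .$$
We have $\mathbf 1^\top\vec L_G=0$. The vector $\vec L_G\mathbf 1$ of out-degrees minus in-degrees is the *imbalance* of $G$.

We write $A_G$ for the adjacency matrix of an undirected graph, $\|\cdot\|$ for the Euclidean and operator norms, and $\|x\|_M=\sqrt{x^\top Mx}$. We use three standard facts.

- **(F1)** A matrix with absolute row sums at most $a$ and absolute column sums at most $b$ has norm at most $\sqrt{ab}$.
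- **(F2)** Suppose the rows of $M$ are taken, without repetition, from $k$ matrices of norm at most $a$. Then $\|M\|\le a\sqrt k$.
- **(F3)** The strictly triangular part of a square matrix $M$ of dimension at most $2^\lambda$ has norm at most $\lambda\|M\|$. Indeed, recursive halving writes it as a sum of $\lambda$ matrices, each made of submatrices of $M$ with disjoint rows and columns.

**Expanders.** A graph is a $\phi$-expander if every cut has at least $\phi$ times as many edges as the smaller of the volumes of its two sides. Cheeger's inequality then gives, for every $x$, a scalar $c$ with
$$\sum_v\deg(v)(x_v-c)^2\le2\phi^{-2}\,x^\top Lx .$$

**Proposition 5** (Expander decomposition). *The edges of a simple unweighted graph on at most $n$ vertices can be partitioned into $\phi$-expanders, with each vertex in $O(\lambda)$ of them, in time $Q$ per edge, where either*

1. *[SW19] $1/\phi$ and $Q$ are $\tilde O(1)$, and the algorithm succeeds with high probability; or*
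2. *[CGL+20] $1/\phi=(\log n)^{O(r^2)}$ and $Q=n^{O(1/r)+o(1)}(\log n)^{O(r^2)}$ for any $1\le r\le O(\log n)$, and the algorithm is deterministic.*

The cited algorithms partition the vertices so that at most half of the edges cross. Repeating on the crossing edges gives the form above.

**Proposition 6** (Worst-case pruning [MPS25, Theorem 1.1]). *There is a deterministic algorithm that, given an $m$-edge $\phi$-expander, processes up to $\tilde\Omega(\phi m)$ edge deletions. Each deletion takes time $\tilde O(\phi^{-2})$ and prunes $\tilde O(\phi^{-2})$ further vertices. At all times, the current graph induced on the unpruned vertices is an $\tilde\Omega(\phi)$-expander.*

## 3 A fully dynamic directed sparsifier against an adaptive adversary

In this section we prove the following theorem.

**Theorem 7** (Formal version of Theorem 2). *For $\varepsilon\in(0,1)$, one can explicitly maintain a reweighted subgraph $S$ of $G$ and a weighted directed graph $F$ on $V$ such that*

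- *$S\cup F$ is an $\varepsilon$-approximation of $G$, and*
- *$(1-\varepsilon)L_G\preceq L_S\preceq(1+\varepsilon)L_G$.*

*Together they have $\tilde O(\varepsilon^{-2}n)$ arcs, and the worst-case update time is $\tilde O(\varepsilon^{-1})$. This holds with high probability, even if the adversary sees all past random bits.*

For an undirected input, orient the edges arbitrarily and output $S$.

Sections 3.1–3.3 solve the thinning problem. Section 3.4 gives the patching, and Section 3.5 reduces general graphs to thinning. Everything except Lemma 10 and the choice of expander decomposition is deterministic and will be reused in Section 4.

### 3.1 Thinnings and row samplers

In Sections 3.1–3.3, graphs are simple, undirected and unweighted, with maximum degree at most $d$. The parameter $K$ is a positive integer.

**Definition 8.** A subgraph $H\subseteq G$ is a *$(K,\eta)$-thinning* of $G$ if $\|KA_H-A_G\|\le\eta$ and $|K\deg_H(v)-\deg_G(v)|\le\eta$ for every $v$.

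**Definition 9.** A *$(d,K,\delta)$-row sampler of cost $\sigma$* receives a vertex set $U$ and read access to $G$. In time $\sigma|U|$ it returns sets $R_v\subseteq N(v)$ for $v\in U$. The matrix with rows $K\mathbf 1_{R_v}-\mathbf 1_{N(v)}$ must have norm at most $\delta d$, and its row sums must lie in $[-\delta d,\delta d]$.

The choices at the two ends of an edge need not agree, and nothing is required of column sums.

**Lemma 10.** *If $\delta\le1$ and $d/K\ge C\lambda\delta^{-2}$ for a large constant $C$, there is a $(d,K,\delta)$-row sampler of cost $\tilde O(d/K)$ that is correct with high probability.*

*Proof.* Cut each list $N(v)$ into blocks of $K$ positions, padding the last block with blanks. Choose one position from each block, uniformly and independently. Every row sum is then at most $K\le\delta d$ in absolute value.

The error matrix is a sum of independent mean-zero matrices $e_v(\xi-\mathbb E\xi)^\top$, one per block. Here $\xi=Ke_u$ if $u$ is chosen and $\xi=0$ for a blank. Each term has norm at most $2K$, and $\mathbb E\,\xi\xi^\top$ is $K$ times the diagonal indicator matrix of the block. Hence both variance matrices have norm at most $Kd$. By the matrix Bernstein inequality [Tro12], the norm exceeds $\delta d$ with probability at most $2^\lambda\exp(-\Omega(\delta^2d/K))$. ∎

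**Proposition 11** (Dynamic thinning). *There is a constant $C$ with the following property. Let $\delta\le1/(C\lambda^4)$ and $\rho=d/K\ge\delta^{-2}$. Given a $(d,K,\delta)$-row sampler of cost $\sigma\ge\rho$, one can maintain a $(K,C\lambda^4\delta d)$-thinning of a fully dynamic graph of maximum degree at most $d$. The worst-case recourse is $\tilde O(1/\delta)$, and the worst-case update time is $\tilde O(\sigma/(\delta\rho))$. Apart from the sampler, the algorithm is deterministic.*

### 3.2 Two greedy lemmas

The first lemma is the cup game of Dietz and Sleator [DS87].

**Lemma 12.** *Consider nonnegative counters, initially zero. A* greedy step *resets a largest counter to zero. Suppose that between consecutive greedy steps, and before the first, the increments total at most $z$. Arbitrary decrements are allowed. Then no counter ever exceeds $z(\lambda+1)$.*

*Proof.* Let $\Psi=\sum_ve^{c_v/z}$, where $c_v$ are the counters. Let $c^*$ be the largest counter just before a greedy step. By convexity, $\Psi$ has grown by at most $e^{c^*/z}$ since the previous greedy step. The step itself lowers $\Psi$ by $e^{c^*/z}-1$.

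So after each greedy step, $\Psi$ is at most the number of counters plus the number of steps, which is at most $2^\lambda$. Every counter is then at most $z\lambda$, and it gains at most $z$ before the next step. ∎

The second lemma turns a bound in operator norm into a bound on every degree. Its proof uses dyadic intervals as in the Rademacher–Menshov inequality.

**Lemma 13.** *Let $E_0=0,E_1,\dots,E_T$ be symmetric matrices of norm at most $\mu$, with $T<2^{\lambda-1}$, and put $g_s=E_s\mathbf 1$. Suppose that:*

1. *step $s$ changes only the row and column of one vertex $v_s$, and $|g_s(v_s)|\le\mu$;*
2. *among any $q$ consecutive steps, some step $s$ is* greedy*, meaning that $|g_{s-1}(v_s)|\ge\|g_{s-1}\|_\infty-2\mu$.*

*Then $\|g_T\|_\infty=O(\mu\lambda^2\sqrt q)$.*

*Proof.* Let $J=(s,s']$ be an interval of steps and let $U=\{v_i:i\in J\}$. Outside $U$, the vector $g_{s'}-g_s$ agrees with $(E_{s'}-E_s)\mathbf 1_U$. Therefore
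$$\sum_{v\notin U}(g_{s'}(v)-g_s(v))^2\le4\mu^2|J|.\tag{1}$$

Put $\eta=12\mu\lambda\sqrt q$. For $j\ge1$, let $s_j$ be the last index with $\|g_{s_j}\|_\infty\le j\eta$, and let $u_j=T-s_j$. We claim that $u_{j+1}\le u_j/4+q$.

Take a greedy step $s\ge s_{j+1}+2$, and let $v=v_s$. Then $|g_{s-1}(v)|>(j+1)\eta-2\mu$. Let $s'$ be the later of $s_j$ and the last step before $s$ whose vertex is $v$. Then $|g_{s'}(v)|\le j\eta$. So $g(v)$ changes by more than $\eta/2$ over $(s',s-1]$, and no step in this interval has vertex $v$.

Split $(s',s-1]$ into at most $2\lambda$ dyadic intervals. By Cauchy–Schwarz, the squared changes of $g(v)$ over them sum to at least $\eta^2/(8\lambda)$. Different greedy steps use different pairs (vertex, dyadic interval).

All these intervals lie in $(s_j,T]$, and the dyadic subintervals of $(s_j,T]$ have total length at most $\lambda u_j$. By (1), the number of greedy steps $s\ge s_{j+1}+2$ is at most $32\mu^2\lambda^2u_j/\eta^2\le u_j/(4q)$. By hypothesis 2 it is at least $(u_{j+1}-q)/q$. This proves the claim.

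Iterating gives $u_{\lambda+1}\le3q$. For any $v$, apply (1) to the interval ending at $T$ and starting at the later of $s_{\lambda+1}$ and the last step with vertex $v$. This gives $|g_T(v)|\le(\lambda+1)\eta+2\mu\sqrt{3q}$. ∎

### 3.3 Proof of Proposition 11

We first process the updates in *rounds* of $\tau=\lfloor c\delta\rho/\lambda^3\rfloor$ updates, where $c$ is a small constant. Since $\delta\rho\ge1/\delta\ge C\lambda^4$, we have $\tau\ge1$. At the end we spread the work of each round over individual updates.

**Records.** Each vertex $v$ has a *record*, which consists of a snapshot of $G$ and a set $R_v$ returned by the sampler on that snapshot. Initially both are empty. The vertices are linearly ordered, initially arbitrarily. There are two operations.

- To *install* a record at $v$, replace its old record and move $v$ to the front of the order. Delete all edges of $H$ at $v$. Then add to $H$ each edge $uv$ with $u\in R_v$ that is currently in $G$.
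- To *touch* $v$, call the sampler on $\{v\}$ and the current graph, and install the result.

**Counters.** We keep the list of updates at $v$ since $v$ was last touched, and write $a(v)$ for its length. A second counter $b(v)$ increases by one with each update at $v$. When a record is installed at $u$, we reset $b(u)$ to zero, and increase $b(v)$ by one for each entry $uv$ in the list of $u$.

**One round** consists of three steps.

1. Apply the next $\tau$ updates to $G$, removing deleted edges from $H$.
2. Touch a vertex with largest $a(v)$. Then touch one with largest $b(v)$. Then touch one with largest $|K\deg_H(v)-\deg_G(v)|$.
3. Advance all running jobs.

There is one *job* for each dyadic interval $I$ of at least two rounds, and it runs during the $|I|$ rounds after $I$. In the first half it calls the sampler on the at most $3|I|$ vertices touched in $I$, using the snapshot at the end of $I$. In the second half it installs the resulting records, at most six per round, skipping vertices that have been touched after $I$.

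One job of each length runs at a time, so a round has $O(\lambda)$ installations. The snapshot in the record of $v$ is never older than the last touch of $v$.

**Stale pairs.** A pair $\{u,v\}$ is *owned* by the vertex nearer the front. It is *stale* if it has been updated since its owner's snapshot.

Vertex $v$ owns at most $a(v)$ stale pairs. Now consider a stale pair $\{u,v\}$ owned by $u$. The last installation at $u$ came after the last reset of $b(v)$. If the pair was updated after that installation, the update was counted in $b(v)$ directly. Otherwise the update was in the list of $u$ at the installation, and was counted then. So $v$ lies in at most $a(v)+b(v)$ stale pairs.

The counters $a$ gain $2\tau$ per round in total, so $a(v)=O(\tau\lambda)$ by Lemma 12. The counters $b$ therefore gain $O(\tau\lambda^2)$ per round, so $b(v)=O(\tau\lambda^3)$. For small $c$, every vertex lies in at most $\delta\rho$ stale pairs.

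**Adjacency error.** Let $M$ be the matrix whose row $v$ is $K\mathbf 1_{R_v}-\mathbf 1_{N(v)}$, with $N(v)$ taken in the snapshot of $v$.

Consider a record produced for an interval $I$, treating a touch as the case $|I|=1$. It is installed, if at all, before the job of the parent of $I$ begins installing. It has been replaced by the time that job ends, either by that job or by a touch. This is at most $3|I|$ rounds after $I$.

Hence the nonzero rows of $M$ come from $O(\lambda)$ calls to the sampler. By (F2), $\|M\|=O(\sqrt\lambda\,\delta d)$.

Define a symmetric matrix $E$ with zero diagonal by $E_{uv}=E_{vu}=M_{vu}$ when $v$ owns $\{u,v\}$. By (F3), $\|E\|\le\mu$ for some $\mu=\Theta(\lambda^{3/2}\delta d)$ with $\mu\ge\delta d$.

The matrices $E$ and $KA_H-A_G$ agree on pairs that are not stale, and differ by at most $K$ on stale pairs. So their difference has absolute row sums, and hence norm, at most $K\delta\rho=\delta d$.

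**Degree error.** The matrix $E$ changes only at installations. An installation at $v$ changes only row and column $v$. Afterwards $v$ owns all its pairs, so row $v$ of $E$ equals row $v$ of $M$. Its sum is at most $\delta d$ in absolute value.

The true degree errors differ from $E\mathbf 1$ by at most $\delta d$. So the third touch of each round is greedy in the sense of Lemma 13. That lemma, with $q=O(\lambda)$, gives $\|E\mathbf 1\|_\infty=O(\lambda^4\delta d)$.

Thus $H$ is a $(K,O(\lambda^4\delta d))$-thinning after every edge update and every installation. In particular, its degrees are at most $2\rho$. A round therefore makes $O(\lambda\rho)$ changes to $H$ and takes time $\tilde O(\sigma)$.

**Worst-case bounds.** Run the algorithm on a delayed copy of $G$. Spread the time and the changes of each round evenly over the $\tau$ updates that follow it, and publish $H\cap G$. The delayed copy differs from $G$ in at most $2\tau$ pairs, which adds $O(\tau K)=O(\delta d)$ to both errors.

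During an installation at $v$, alternate deletions and insertions. Then $\deg_H(v)$ stays within one of the range between its old and new values, and every other degree changes by at most one. The partial change is a signed star with at most $4\rho$ edges. With weight $K$, its norm is at most $2K\sqrt\rho\le2\delta d$. So the published graph is always a $(K,O(\lambda^4\delta d))$-thinning.

The recourse is $O(\lambda\rho/\tau)=\tilde O(1/\delta)$, and the update time is $\tilde O(\sigma/\tau)=\tilde O(\sigma/(\delta\rho))$. ∎

### 3.4 Explicit patching without extra vertices

**Lemma 14.** *Let $z$ be a dynamic integer vector, initially zero, with $\sum_vz_v=0$ and $\|z\|_\infty\le U\le n^{O(1)}$. One can deterministically maintain a weighted directed graph $F$ with imbalance $z$ such that:*

- *every vertex meets $O(\lambda)$ arcs, of total weight $O(U)$, and meets none if $z_v=0$;*
- *a change to $k$ coordinates of $z$ takes worst-case time $\tilde O(k)$.*

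*Proof.* We may assume $U\ge1$. Let $J=\lfloor\log U\rfloor$. For each $0\le j\le J$ we maintain an integer vector $x^j$ of sum zero, obtained by rounding each entry of $z/2^j$ up or down.

When $k$ coordinates change, round them anew. The sum of $x^j$ is then less than $2k$ in absolute value. While it is positive, some coordinate is rounded up, and we round it down instead. A negative sum is treated symmetrically. So $x^j$ changes in $O(k)$ coordinates. The scales are handled independently of each other.

Put $x^{J+1}=0$ and $y^j=x^j-2x^{j+1}$. Each $y^j$ has sum zero and entries in $[-2,2]$, and $\sum_j2^jy^j=x^0=z$.

At scale $j$, give vertex $v$ a total of $|y^j_v|$ tokens with the sign of $y^j_v$. Maintain a perfect matching between positive and negative tokens. Each matched pair is an arc of weight $2^j$, directed from the positive token to the negative one. When $O(k)$ tokens appear or disappear, match the $O(k)$ free tokens arbitrarily. ∎

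### 3.5 Reduction from general directed graphs

A *$(\delta,\rho,T)$-thinner* is an algorithm that, for each power of two $d\le4n$, maintains a $(K,\delta d)$-thinning of a dynamic graph of maximum degree at most $d$. Here $K=K(d)\ge d/\rho$ is fixed in advance, and the worst-case update time is $T$. We assume $\delta\le1$.

We first obtain an approximation relative to the current degrees.

**Lemma 15.** *Suppose we have a $(\delta,\rho,T)$-thinner. Let $C$ be a fully dynamic unweighted directed graph with $n_C$ non-isolated vertices. Let $D$ be the diagonal matrix of its total (in plus out) degrees. In worst-case update time $\tilde O(T)$, one can maintain a reweighted subgraph $S$ and a directed graph $F$, with $\tilde O(\rho n_C)$ arcs in total, such that for all vectors $x,y$ and scalars $c,c'$,*
$$|x^\top(\vec L_C-\vec L_{S\cup F})y|\le O(\delta)\|x-c\mathbf 1\|_D\|y-c'\mathbf 1\|_D,\qquad|x^\top(L_C-L_S)x|\le O(\delta)\|x-c\mathbf 1\|_D^2 .$$

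*Proof.* **Classes.** Each arc stores an estimate of the degree of each endpoint, and the arcs at $v$ wait in a queue. A new arc receives the current degrees and joins the back. After each update at $v$, the first two arcs in the queue receive the current $\deg(v)$ and move to the back.

An estimate $k$ thus survives fewer than $k/2$ updates at $v$, so it lies in $[\deg(v)/2,\,2\deg(v)]$. The *class* of an arc is the largest power of two $d$ that is at most both of its estimates. Both endpoints then have degree at least $d/2$, and one has degree less than $4d$. So class $d$ has at most $4dn_C$ arcs.

**Copies.** For each $v$ and $d$, store the outgoing arcs of class $d$ in one array and the incoming ones in another. A gap left by a deletion is filled with the last entry. Cut each array into blocks of $d$ positions, and call the nonempty blocks *copies* of $v$.

Each arc of class $d$ joins two copies. This defines a simple bipartite graph $\Gamma_d$ of maximum degree at most $d$. An update to $C$ causes $O(1)$ updates to these graphs.

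Let $k_d(v)$ be the number of copies of $v$ in $\Gamma_d$, and $\deg_d(v)$ its number of arcs of class $d$. Then $k_d(v)\le\deg_d(v)/d+2$, and $k_d(v)=0$ when $d>2\deg(v)$. Hence $\Gamma_d$ has at most $10n_C$ copies, and
$$\sum_d d\,k_d(v)\le9\deg(v).\tag{2}$$

**The output.** Maintain a thinning $H_d$ of $\Gamma_d$, and orient both graphs as in $C$. The imbalances of $\Gamma_d$ and $KH_d$ differ by an integer vector with sum zero and entries at most $\delta d$ in absolute value. Let $F_d$ be the patch for this vector from Lemma 14.

Obtain $S$ from the graphs $KH_d$, and $F$ from the graphs $F_d$, by merging the copies of each vertex and discarding loops. Each copy meets at most $2\rho+O(\lambda)$ arcs, which gives the size bound.

The matrix $\vec L_{\Gamma_d}-K\vec L_{H_d}$ is a diagonal matrix of degree errors minus one block of the adjacency error. So its norm is at most $2\delta d$. The same bound holds for $L_{\Gamma_d}-KL_{H_d}$. By (F1), $\|\vec L_{F_d}\|=O(\delta d)$.

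Let $x^{(d)}$ assign the value $x_v$ to every copy of $v$ in $\Gamma_d$. By Cauchy–Schwarz and (2),
$$|x^\top(\vec L_C-\vec L_{S\cup F})y|\le\sum_dO(\delta d)\|x^{(d)}\|\,\|y^{(d)}\|\le O(\delta)\|x\|_D\|y\|_D .$$
The undirected bound follows in the same way. Both error matrices have $\mathbf 1$ in their left and right kernels, so we may shift $x$ and $y$ by constants. ∎

We apply this lemma to the parts of a dynamic decomposition. A part need not be an expander itself. It suffices that it lie inside a well-connected subgraph, and these subgraphs may overlap. This freedom lets us move edges between parts one at a time. The proof of the next lemma is in Appendix A.

**Lemma 16** (Dynamic expander cover). *Let $\phi$ and $Q$ be as in Proposition 5. There is a $\kappa=(\lambda/\phi)^{O(1)}$ for which the following holds. For a fully dynamic simple graph $G$, one can maintain a partition of the edges into at most $\kappa$ loose edges and parts $C_1,C_2,\dots$. At all times there are subgraphs $C_i\subseteq X_i\subseteq G$ such that:*

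1. *for each $i$ and $x$, some scalar $c$ satisfies $\sum_v\deg_{X_i}(v)(x_v-c)^2\le\kappa\,x^\top L_{X_i}x$;*
2. *each edge lies in $O(\lambda)$ of the $X_i$, and each vertex is non-isolated in $O(\lambda^2)$ of them.*

*Each update takes worst-case time $\kappa Q$ and causes at most $\kappa$ edge insertions and deletions in the parts. Apart from Proposition 5, the algorithm is deterministic.*

**Proposition 17.** *Let $\delta=c\varepsilon/(\kappa\lambda)$ for a small constant $c$. Given a $(\delta,\rho,T)$-thinner, one can maintain $S$ and $F$ satisfying the two approximation guarantees of Theorem 7. They have $\tilde O(\rho n+\kappa)$ arcs, and the worst-case update time is $\tilde O(\kappa(T+Q))$.*

*Proof.* Write the weights in binary, and separate the arcs $(u,v)$ with $u<v$ from those with $u>v$. This expresses $G$ as a sum of $O(\lambda)$ scaled unweighted graphs whose underlying undirected graphs are simple.

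Run Lemma 16 on each of these graphs, and Lemma 15 on each part. Add up the scaled outputs, and put the loose arcs into $S$ unchanged. The size and time bounds follow from the two lemmas.

Index the parts of all these graphs together, and give $X_i$ the scale of its graph. Then $\sum_iL_{X_i}\preceq O(\lambda)L_G$. Degrees in $C_i$ are at most those in $X_i$. By Lemma 15, item 1 of Lemma 16, and Cauchy–Schwarz,
$$|x^\top(\vec L_G-\vec L_{S\cup F})y|\le O(\delta\kappa)\sum_i\|x\|_{L_{X_i}}\|y\|_{L_{X_i}}\le O(\delta\kappa\lambda)\|x\|_{L_G}\|y\|_{L_G}.$$
The bound for $L_S$ is proved in the same way. ∎

*Proof of Theorem 7.* We may assume $\varepsilon\ge1/n$, since otherwise $G$ itself is small enough. Use Proposition 5(1), so that $\kappa$ and $Q$ are $\tilde O(1)$.

Lemma 10 and Proposition 11, applied with accuracy $\delta/(C\lambda^4)$, give a $(\delta,\tilde O(\delta^{-2}),\tilde O(\delta^{-1}))$-thinner. When $d$ is too small for Lemma 10, take $K=1$ and keep every edge. Now apply Proposition 17.

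Randomness is used only in polynomially many calls to Lemma 10 and Proposition 5. Each call works on a snapshot that is fixed before its random bits are drawn. Its success depends only on that snapshot and its output. So all calls succeed with high probability, whatever the adversary sees. When they do, the rest of the analysis holds for every update sequence. ∎

## 4 A deterministic fully dynamic sparsifier

In this section we replace Lemma 10 by a deterministic construction.

**Theorem 18** (Formal version of Theorem 3). *For every integer $r\ge1$, there is a deterministic algorithm that explicitly maintains $S$ and $F$ satisfying the two approximation guarantees of Theorem 7. With $\Lambda=(\varepsilon^{-1}\log n)^{2^{O(r)}}$, they have at most $n\Lambda$ arcs, and the worst-case update time is $n^{O(1/r)+o(1)}\Lambda$. The hidden constants are absolute, and $r$ may depend on $n$.*

For Theorem 3(1), let $r$ tend to infinity slowly enough that $\Lambda=n^{o(1)}$. For Theorem 3(2), take $r$ to be a large constant. We assume $\Lambda\le n$ throughout, since otherwise we can output $G$.

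Section 4.1 gives the static signing algorithm, and Section 4.2 turns it into a thinner.

### 4.1 Signing a graph in almost-linear time

For $s\in\{\pm1\}^{E(G)}$, let $A_s$ be the signed adjacency matrix of $G$.

**Lemma 19.** *There is a constant $c$ with the following property. Let $0<\delta\le1/2$ and $d=\lceil(\lambda/\delta)^{2^{cr}}\rceil\le n$. Let $G$ be a simple graph with $m$ edges and maximum degree at most $d$, whose vertices are integers in $[0,2^\lambda)$. In deterministic time $m\,n^{O(1/r)}d^{O(1)}$, one can find signs $s$ and a set $B$ of at most $m/(2d)$ vertices such that the rows of $A_s$ outside $B$ form a matrix with norm at most $\delta d$ and row sums in $[-\delta d,\delta d]$.*

*Proof.* **Parameters.** Let $k$ be the least positive multiple of $8$ with $d^{kr/2}\ge2^\lambda$. Put
$$N=d^k,\qquad b=d^{k/2},\qquad\ell=2^{r+1}k,\qquad t=\big\lceil(4r+9)(18\,\delta^{-2k})^{2^{r+1}}\big\rceil,\qquad\Delta_j=N^2t^j .$$
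Then $b^r\ge2^\lambda$, $N\le d^8\,2^{2\lambda/r}$ and $k\le2\lambda+8$. Both $\ell$ and $t^{1/k}$ are at most $(\lambda/\delta)^{2^{O(r)}}$, with a hidden constant independent of $c$. So for large $c$,
$$(4k)^{2k}d^{-k/16}\le\tfrac12\delta^{2k},\qquad9\ell t^4(2\ell)^{2k}\le d^{k/4},\qquad t^r\le N,\qquad4(r+2)\le\delta^2d.\tag{3}$$

**Families of walks.** For a walk $P$, let $Z(P)$ be the set of edges it uses an odd number of times. Its sign is $\chi(P)=\prod_{e\in Z(P)}s_e$. Its *head* and *tail* are its first and last $k$ steps.

Before choosing any signs, we construct families $\mathcal F_0,\dots,\mathcal F_r$. The family $\mathcal F_j$ consists of walks of length $2^{j+1}k\le\ell$, is closed under reversal, and satisfies:

- **(a)** each walk of length $k$ is the head of at most $Nt^j$ members;
- **(b)** no two members have both the same head and the same tail;
- **(c)** for each member $P$, at most $k/8$ steps of its head use edges outside $Z(P)$;
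- **(d)** the start and end of each member are congruent modulo $b^j$.

By reversal, (a) and (c) also hold for tails. By (a), each vertex is the start of at most $\Delta_j$ members and the end of at most $\Delta_j$ members.

Let $\mathcal F_0$ consist of all walks $P$ of length $2k$ in which at most $k/8$ steps use edges outside $Z(P)$. Properties (a)–(d) are immediate.

In any other walk of length $2k$, more than $k/16$ steps repeat an earlier edge. Choose the positions of these steps, and then the steps themselves. This shows that the number of excluded walks from any vertex is at most
$$2^{2k}(2k)^{2k}d^{2k-k/16}\le\tfrac12(\delta d)^{2k}.\tag{4}$$

**Grouping.** Given $\mathcal F_j$, we extract disjoint *groups*. Each consists of exactly $t$ walks with a common start. There are two phases.

*Phase 1.* While possible, extract $t$ walks with the same start, the same end, and pairwise distinct sets $Z(P)$. Call these groups *heavy*.

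Fix a start, an end and a set $Z$. To specify a head satisfying (c), say which steps lie in $Z$, and then choose each step. There are at most $(2\ell)^kd^{k/8}$ possibilities, and the same number for the tail. By (b), at most
$$\omega=(2\ell)^{2k}d^{k/4}$$
members have this start, end and set $Z$. So after Phase 1, at most $t\omega$ ungrouped walks share a start and an end.

*Phase 2* (only for $j<r$). For ungrouped walks $P,P'$ with the same start, say that $P$ *blocks* $P'$ if

- **(i)** the tail of $P'$ shares an edge with $P$; or
- **(ii)** the tails of $P$ and $P'$ are the tails of two walks in a group already formed in this phase, at any start.

Fix $P$. Condition (i) leaves at most $2\ell N$ possibilities for the end of $P'$, since that end is within $k-1$ steps of an endpoint of an edge of $P$. Condition (ii) leaves at most $Nt^{j+1}$, by (a). So $P$ blocks at most $\beta=3\ell t^{j+2}\omega N$ walks.

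Consequently, every nonempty set of ungrouped walks contains one that blocks, or is blocked by, at most $2\beta$ others in the set. Repeatedly choose such a walk and set aside those others. From any $3t\beta$ walks, this selects $t$ walks none of which blocks another.

Sort the ungrouped walks into classes according to their start and their end modulo $b^{j+1}$. While a class has at least $3t\beta$ walks, extract a group from it as just described. Call these groups *light*.

By (d) there are at most $b$ classes per start. By (3), the number of walks left ungrouped at any start is at most
$$3t\beta b=9\ell t^{j+3}(2\ell)^{2k}d^{3k/4}N\le\Delta_j/t .$$
For $j=r$, property (d) says that every walk is closed. Then Phase 1 alone leaves at most $t\omega\le\Delta_r/t$ walks per start.

**The next family.** For each light group and each ordered pair $P\ne P'$ in it, put into $\mathcal F_{j+1}$ the reverse of $P$ followed by $P'$. This walk has sign $\chi(P)\chi(P')$. Its head is the reversed tail of $P$, and its tail is that of $P'$. We check the four properties.

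- (a) holds because each walk is paired with fewer than $t$ others.
- (b) holds within a group because its tails are distinct, by (i). It holds across groups by (ii).
- (c) holds because $P'$ avoids the edges of the tail of $P$, by (i). So these edges keep the parity they had in $P$.
- (d) holds by the definition of the classes.

Moreover $|\mathcal F_j|\le t^j|\mathcal F_0|\le(2m/d)\Delta_j$.

**Choosing the signs.** Let $h_j(v)$ be the sum of $\big(\sum_{P\in g}\chi(P)\big)^2$ over the heavy groups $g$ of $\mathcal F_j$ that end at $v$. Define
$$\Phi_v=\frac1d\Big(\sum_{e\ni v}s_e\Big)^2+\sum_{j=0}^r\frac{h_j(v)}{\Delta_j}.$$
For uniformly random signs, walks with distinct sets $Z$ have uncorrelated signs. So each heavy group contributes $t$ to the expectation of $h_j$, and
$$\mathbb E\sum_v\Phi_v\le2(r+2)\,m/d .$$

Expand $\sum_v\Phi_v$ as a multilinear polynomial in $s$. The method of conditional expectations finds signs for which it is at most its mean. Let $B=\{v:\Phi_v>4(r+2)\}$. Then $|B|\le m/(2d)$. For $v\notin B$, the row sum is at most $\sqrt{4(r+2)d}\le\delta d$ in absolute value.

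By (3), each family has at most $2mN^3$ walks, with at most $N^3$ at any start. Grouping by exhaustive comparison, using a dictionary for (ii), takes time $mN^{O(1)}$. So does fixing the signs. This is the claimed running time.

**Bounding the norm.** Define the symmetric matrices
$$M_j=\sum_{P\in\mathcal F_j}\chi(P)\,e_{\mathrm{start}(P)}e_{\mathrm{end}(P)}^\top\quad(0\le j\le r),\qquad M_{r+1}=0 .$$
Let $a_j$ be the maximum of $\|M_jx\|/\Delta_j$ over unit vectors $x$ that vanish on $B$. Fix such an $x$, and split $M_j$ into its ungrouped and grouped walks.

By (F1), the ungrouped part has norm at most $\Delta_j/\sqrt t$.

For a group $g$, put $Y_g=\sum_{P\in g}\chi(P)x_{\mathrm{end}(P)}$. At most $\Delta_j/t$ groups share a start. By Cauchy–Schwarz, the grouped part maps $x$ to a vector of squared norm at most $(\Delta_j/t)\sum_gY_g^2$. The heavy groups give
$$\sum_{g\text{ heavy}}Y_g^2=\sum_vx_v^2\,h_j(v)\le4(r+2)\Delta_j .$$
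For the light groups, expand the squares. The diagonal terms sum to at most $\Delta_j$, and the cross terms are exactly the walks of $\mathcal F_{j+1}$. Hence
$$\sum_{g\text{ light}}Y_g^2\le\Delta_j+x^\top M_{j+1}x\le\Delta_j+t\Delta_j\,a_{j+1}.$$

With $\theta=(4r+9)/t\le1$, we obtain
$$a_j\le t^{-1/2}+\sqrt{a_{j+1}+\theta},\qquad\text{and so}\qquad a_j+\theta\le3\sqrt{a_{j+1}+\theta}.$$
Since $a_{r+1}=0$, it follows that $a_0\le9\,\theta^{1/2^{r+1}}\le\delta^{2k}/2$, by the choice of $t$.

By (4) and (F1), $\|A_s^{2k}-M_0\|\le(\delta d)^{2k}/2$. Jensen's inequality, applied to the spectral decomposition of $A_s^2$, now gives
$$\|A_sx\|^{2k}=(x^\top A_s^2x)^k\le x^\top A_s^{2k}x\le a_0\Delta_0+\tfrac12(\delta d)^{2k}\le(\delta d)^{2k}.$$
So the columns of $A_s$ outside $B$ form a matrix of norm at most $\delta d$. By symmetry, so do the rows. ∎

**Corollary 20.** *For $0<\delta\le1/2$ there is a $\rho_0=(\lambda/\delta)^{2^{O(r)}}$ such that, if $\rho_0\le n$, then for every $d\ge\rho_0$ there is a deterministic $(d,2,\delta)$-row sampler of cost $d\cdot n^{O(1/r)}\rho_0^{O(1)}$.*

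*Proof.* Let $\rho_0$ be the degree in Lemma 19 for accuracy $\delta'=\delta/(2\sqrt\lambda)$. Given $U$, take the at most $d|U|$ edges that meet $U$. Split each vertex into at most $2d/\rho_0$ copies of degree at most $\rho_0$.

Initially all copies are *pending*. Apply Lemma 19 to the edges that meet pending copies. Each pending copy outside $B$ keeps its signed row and ceases to be pending. At most half of the edges meet $B$, so after at most $\lambda$ repetitions all rows are assigned.

By (F2), the resulting signed matrix has norm at most $\sqrt\lambda\,\delta'\rho_0$. It need not be symmetric. Its row sums are at most $\delta'\rho_0$ in absolute value. Merging the copies multiplies both bounds by at most $2d/\rho_0$.

Let $R_v$ be the set of neighbours with sign $+1$ in row $v$. Then row $v$ equals $2\mathbf 1_{R_v}-\mathbf 1_{N(v)}$, as required. ∎

### 4.2 From signings to a dynamic thinner

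Thinnings compose. If $H$ is a $(K,\delta d)$-thinning of a graph of maximum degree at most $d$, then $H$ has maximum degree at most $d'=(1+\delta)d/K$. A $(K',\delta d')$-thinning of $H$ is then a $(KK',((1+\delta)^2-1)d)$-thinning of the original graph. By induction, $p\le1/\delta$ successive thinnings of relative error $\delta$ have total error at most $2p\delta d$.

Chaining $\log n$ dynamic halvings would multiply their recourse bounds, which is too expensive. But the recourse in Proposition 11 does not depend on $K$. So we halve many times statically, and use only $r$ dynamic stages.

**Lemma 21.** *Let $0<\delta\le1$, and suppose that $\Lambda'=(\lambda/\delta)^{2^{O(r)}}$ is at most $n$. There is a deterministic $(\delta,\Lambda',n^{O(1/r)}\Lambda')$-thinner.*

*Proof.* Put $\delta_1=\delta/(C'\lambda^{10})$ for a large constant $C'$. Let $\rho_1\ge\delta_1^{-2}$ be the threshold of Corollary 20 for accuracy $\delta_1$. In this proof, $Q'$ denotes quantities of the form $n^{O(1/r)}(\lambda/\delta)^{2^{O(r)}}$.

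*Static halving.* Suppose $d\ge2\rho_1$. Run Proposition 11 with the sampler of Corollary 20, and insert the edges of a static graph one by one. This computes a $(2,O(\lambda^4\delta_1d))$-thinning in time $Q'$ per edge.

*A sampler for large $K$.* Let $K$ be a power of two with $d/K\ge\rho_1$. Given $U$, apply static halving $\log K\le\lambda$ times to the graph of edges that meet $U$. Return the neighbourhoods of the vertices of $U$ in the result. By composition, this is a $(d,K,O(\lambda^5\delta_1))$-row sampler of cost $dQ'$.

*One dynamic stage.* With this sampler, Proposition 11 maintains a $(K,O(\lambda^9\delta_1d))$-thinning. Its worst-case recourse is $\tilde O(1/\delta_1)$, and its worst-case update time is $KQ'$.

*The chain.* Let $d\le4n$. If $d<2\rho_1$, keep every edge. Otherwise, let $K$ be the largest power of two with $d/K\ge\rho_1$. Write $K=K_1\cdots K_r$, where each $K_i$ is a power of two that is at most $8n^{1/r}$.

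Run $r$ dynamic stages, where stage $i$ thins the output of stage $i-1$ by the factor $K_i$. Pass on deletions before insertions, so that the degree bounds hold throughout. The degree bound of stage $i$, divided by $K_i$, is at least $\rho_1$, as needed.

Since $r\le\lambda$, the total error is $O(\lambda^{10}\delta_1d)\le\delta d$. Also $d/K<2\rho_1$. One update causes at most $(\lambda/\delta)^{O(r)}\le n$ updates in any stage, and each costs at most $8n^{1/r}Q'$. ∎

*Proof of Theorem 18.* Use Proposition 5(2), so that $\kappa=(\log n)^{O(r^2)}$. Apply Proposition 17 with the thinner of Lemma 21. Here $\lambda/\delta=\varepsilon^{-1}(\log n)^{O(r^2)}$, so $\Lambda'=(\varepsilon^{-1}\log n)^{2^{O(r)}}$. ∎

## A Dynamic expander cover

*Proof of Lemma 16.* A deleted edge that is inserted again is treated as a new edge. Below, $\kappa$ denotes quantities of the form $(\lambda/\phi)^{O(1)}$.

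**One expander.** Let $Y$ be a $\phi$-expander with $m$ edges. Replace each vertex $v$ by a *gadget*: a constant-degree expander with one node for each edge at $v$. Attach each edge of $Y$ to its two nodes. This is the standard expander split, and it can be built deterministically in linear time [CGL+20].

The resulting graph $Y'$ has bounded degree and is an $\Omega(\phi)$-expander. To see this, take a cut with $k$ edges, and move each gadget to the side that holds most of its nodes. This moves $O(k)$ nodes and yields a cut of $Y$ with $O(k)$ edges. So one side of the original cut has $O(k/\phi)$ nodes.

Run Proposition 6 on $Y'$, and let $p\ge0$ be the number of deletions it supports. Then $m/(p+1)=\tilde O(1/\phi)$. Let $X$ consist of the undeleted edges of $Y$ whose two nodes are both unpruned.

Given $x$, extend it to be constant on each gadget. Gadget edges then contribute nothing to the quadratic form, and each edge of $X$ at $v$ has its own node. So Cheeger's inequality for the pruned graph gives item 1 for $X$.

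At each deletion we *mark* the edges that leave $X$. We also mark $\lceil m/(p+1)\rceil$ further edges, or all remaining edges if there are fewer. These further edges stay in $X$. At deletion number $p+1$ every edge is marked, and we set $X=\emptyset$ without calling the pruning algorithm.

Thus each deletion takes time $\kappa$ and marks at most $\kappa$ edges, and every unmarked edge lies in $X$.

**Jobs.** Time is measured in updates to $G$. An edge is *released* when it is inserted, and may be released again as described below. A released edge leaves its part, if it has one, and becomes loose. An edge *belongs to* an interval $I$ if it is present and its latest release occurred in $I$.

For each dyadic interval $I$ with $|I|\ge4$, a job runs during the next $|I|$ updates.

1. In the first quarter, it applies Proposition 5 to the edges that belonged to $I$ at the end of $I$. For each expander it sets up the structure above and an empty part.
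2. In the second quarter, it replays the updates made since the end of $I$, two per step, passing deletions to the expanders. It has then caught up, and it passes on later deletions immediately.
3. In the second half, it scans its edges. Each edge that still belongs to $I$ is moved from its present location to the part of its expander.

Whenever the job marks an edge that still belongs to $I$, that edge is released. A job's structures are kept until the job of the parent interval finishes, which is at most $3|I|$ updates after $I$. So $O(\lambda)$ jobs are alive at any time.

**Correctness.** A job's parts are empty until it has caught up, and until then we take its graphs $X_i$ to be empty. After that, its graphs $X_i$ are subgraphs of the current $G$. An edge in one of its parts belongs to $I$, so it is unmarked and lies in the corresponding $X_i$.

The parent's scan begins after the scan for $I$ has ended. It moves every edge that still belongs to $I$. So a job's parts are empty when its structures are discarded.

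Within one job, the $X_i$ are edge-disjoint and each vertex lies in $O(\lambda)$ of them. This gives item 2.

**Cost.** Each live job processes at most two deletions per update, so at most $\kappa$ edges are released per update. The job for $I$ therefore has at most $\kappa|I|$ edges. It spends time $\kappa Q$ and moves at most $\kappa$ edges per update.

Within eight updates, a loose edge is deleted, released again, or moved into a part. So at most $\kappa$ edges are loose at any time. ∎

## B Subgraph sparsifiers and short cycles

**Proposition 22.** *Suppose an algorithm explicitly maintains, against an adaptive adversary, a reweighted subgraph $H\subseteq G$ with the same imbalance as $G$ and at most $s$ arcs. Suppose its worst-case update time is $T$. Then all but $s$ edges of any $m$-edge graph can be partitioned into cycles of length at most $T+1$ in time $\tilde O(mT)$.*

*Proof.* Orient the edges arbitrarily and insert them. While more than $s$ arcs remain, delete an arc $(u,v)$ that is not in $H$. The resulting change in $H$ is supported on at most $T$ remaining arcs, and its imbalance is $e_v-e_u$. Ignoring directions, these arcs therefore contain a path from $u$ to $v$. Output the cycle formed by this path and $(u,v)$, and delete the arcs of the path. Each arc is inserted once and deleted at most once. ∎

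With $s=\tilde O(n)$ and $T=\tilde O(1)$, this would be a nearly-linear time decomposition into cycles of polylogarithmic length. The fastest such decomposition we know takes time $m^{1+o(1)}$ [PY19].
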